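\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\bar d}

\title{Pseudomanifolds in uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $k\geq 3$, the largest $n$-vertex $k$-uniform hypergraphs containing no closed pseudomanifold have $\Theta(n^{k-1}(\log n)^{k-2})$ edges. In particular, the extremal number for immersions of closed surfaces, which Janzer, Sudakov and Tomon showed to be $n^{2+o(1)}$, has order exactly $n^2\log n$. We also show that $n^{k-1}(\log n)^{k-1+\varepsilon}$ edges force a non-empty subgraph in which every $(k-1)$-set has degree $0$ or $r$, for any fixed $r$. We close with some questions.
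\end{abstract}

\maketitle

\section{Introduction}

How many edges force a hypergraph to contain a cycle? For graphs on $n$ vertices the answer is $n$. For a $k$-uniform hypergraph $H$, regarded as a $(k-1)$-dimensional complex, it depends on what we mean by a cycle. Call a $(k-1)$-subset of an edge a \emph{ridge}, and let $\partial H$ be the set of ridges of $H$. If we only want a non-empty subgraph in which all ridges have even degree, then $\binom{n-1}{k-1}+1$ edges suffice by linear algebra. If we want a sphere, many more are needed. Brown, Erd\H{o}s and S\'os \cite{BES} showed that the extremal number of the $2$-sphere is $\Theta(n^{5/2})$. Kupavskii, Polyanskii, Tomon and Zakharov \cite{KPTZ} and Sankar \cite{Sankar} extended this to every fixed closed surface. See \cite{NP} for spheres of higher dimension.

Between these two notions lies the most literal analogue of a graph cycle. A \emph{closed pseudomanifold} is a non-empty $k$-uniform hypergraph each of whose ridges lies in exactly two edges. Let $p_k(n)$ be the maximum number of edges in an $n$-vertex $k$-uniform hypergraph containing no closed pseudomanifold. Then $p_2(n)=n-1$, and stars show that $p_k(n)\geq \binom{n-1}{k-1}$.

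Janzer, Sudakov and Tomon \cite{JST} studied the case $k=3$ in topological language. A \emph{$0$-immersion} of a surface in $H$ is a simplicial map from a triangulation of the surface to $H$ which sends $i$-simplices to $i$-simplices and is injective on the $1$-simplices and on the $2$-simplices. A $3$-uniform hypergraph contains a $0$-immersion of a closed surface if and only if it contains a closed pseudomanifold (Observation \ref{split}). They proved a conjecture of Dellamonica et al.\ \cite{DHL} on $2$-regular subgraphs of linear hypergraphs and applied it to the hypergraph formed by the ridges. This gives
$$\Omega(n^2)\leq p_3(n)\leq n^2\exp\big(O(\sqrt{\log n\log\log n})\big),$$
which leaves open the order of magnitude, and even whether $p_3(n)=O(n^2)$. For $k\geq 4$ this reduction cannot give the exponent $k-1$, since there are linear $k$-uniform hypergraphs with $N$ vertices, $\Omega(N^{2-2/(k-1)})$ edges and no $2$-regular subgraph \cite{JST}. A theorem of Erd\H{o}s \cite{Erdos}, applied to the boundary of the cross-polytope, gives $p_k(n)=O(n^{k-2^{1-k}})$. We know of no earlier bound of the form $n^{k-1+o(1)}$ for $k\geq4$.

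We determine the order of $p_k(n)$ in every dimension.

\begin{theorem}\label{main}
For every $k\geq 3$ there exist $c,C>0$ such that for all sufficiently large $n$,
$$c\,n^{k-1}(\log n)^{k-2}\leq p_k(n)\leq C\,n^{k-1}(\log n)^{k-2}.$$
Moreover, every non-empty $n$-vertex $k$-uniform hypergraph $H$ with at least $C(\log n)^{k-2}|\partial H|$ edges contains an orientable closed pseudomanifold.
\end{theorem}

\begin{corollary}\label{immersion}
The maximum number of edges in an $n$-vertex $3$-uniform hypergraph with no $0$-immersion of a closed surface is $\Theta(n^2\log n)$. The same holds if only orientable surfaces are forbidden.
\end{corollary}

Our second theorem allows any prescribed degree. It is a higher-dimensional version of the Erd\H{o}s--Sauer problem on regular subgraphs of graphs, for which see \cite{JS,PRS}.

\begin{theorem}\label{rtheorem}
Let $k,r\geq 3$ and $\varepsilon>0$, and let $n$ be sufficiently large. Every non-empty $n$-vertex $k$-uniform hypergraph $H$ with at least $(\log n)^{k-1+\varepsilon}|\partial H|$ edges has a non-empty subgraph each of whose ridges lies in exactly $r$ of its edges.
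\end{theorem}

The upper bounds rest on the method of Kim \cite{Kim}, which extends an argument of Mubayi and Verstra\"ete \cite{MV}: count large matchings, find many that cover the same set, and delete the kernel of a sunflower among them. As in \cite{JST}, the vertices to be matched are the ridges. The method needs nearly equal degrees, and we obtain them in three steps. An entropy argument makes the degrees nearly constant within each of $k$ types of ridges. Sampling vertices then equalizes different types. Finally, bundling edges along ridges of the sparsest type removes that type from the count, which saves a logarithmic factor. The lower bound is a random construction with many scales, in the spirit of \cite{PRS}, \cite{DHL} and \cite{BJ}.

Section \ref{prelim} collects our tools. In Sections \ref{regularity} and \ref{trades} we prove Theorems \ref{regthm} and \ref{tradethm}, which give Theorem \ref{rtheorem} and the upper bound in Theorem \ref{main}. Section \ref{lower} completes the proof of Theorem \ref{main}. Section \ref{questions} discusses small pseudomanifolds and poses some questions.

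\section{Preliminaries}\label{prelim}

We write $[N]=\{1,\dots,N\}$, and logarithms have base $2$. A \emph{$k$-graph} is a $k$-uniform hypergraph. We identify it with its edge set, so $|H|$ is its number of edges. The \emph{components} of a closed pseudomanifold are the classes of the equivalence relation on edges generated by sharing a ridge. Each component is itself a closed pseudomanifold, and we say \emph{connected} if there is only one. A closed pseudomanifold is \emph{orientable} if its edges can be oriented so that the two edges on each ridge induce opposite orientations on it.

Suppose that $F$ is $k$-partite with parts $V_1,\dots,V_k$. For an edge $f$, let $f_i$ be its vertex in $V_i$ and let $f^i:=f\setminus\{f_i\}$. We put
$$\partial_iF:=\{f^i:f\in F\},\qquad \bd_i(F):=|F|/|\partial_iF|,$$
and $\Delta_i(F)$ is the largest number of edges of $F$ containing one member of $\partial_iF$.

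We begin with two facts about surfaces. The first is standard, and together with Theorem \ref{main} it gives Corollary \ref{immersion}. We call the $1$-simplices of a surface its \emph{sides}.

\begin{observation}\label{split}
The image of a $0$-immersion of a closed surface is a closed pseudomanifold. Conversely, every connected $3$-uniform closed pseudomanifold $P$ is the image of a $0$-immersion of a connected closed surface, which is orientable if $P$ is.
\end{observation}
\begin{proof}
Every side of a triangulated closed surface lies in two triangles, and a $0$-immersion is injective on sides and triangles. This proves the first statement. For the second, the link of each vertex of $P$ is a disjoint union of cycles. Replace the vertex by one copy for each of these cycles. All links become cycles, while the sides, the triangles and their incidences are unchanged.
\end{proof}

The next lemma uses the usual tree--cotree decomposition of a surface, see \cite{Eppstein}.

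\begin{lemma}\label{count}
There is an absolute constant $C_*$ such that a set of $N$ vertices supports at most $C_*^m(m+N)^{m/2+2}$ connected $3$-uniform closed pseudomanifolds with $m$ edges.
\end{lemma}
\begin{proof}
We may assume $N\geq4$. By Observation \ref{split}, it is enough to count, up to isomorphism, connected closed surfaces $S$ with $m$ triangles whose vertices have labels in $[N]$, repetitions allowed. Suppose $S$ has $v$ vertices. It has $3m/2$ sides.

Choose a spanning tree $T$ of the $1$-skeleton. A tree does not separate $S$, so the dual graph has a spanning tree $T^*$ which crosses no side in $T$. Let $X$ be the set of sides which are neither in $T$ nor crossed by $T^*$. Its size is
$$g=\tfrac{3m}{2}-(v-1)-(m-1)=\tfrac m2+2-v.$$
Gluing the triangles along $T^*$ gives a triangulated $(m+2)$-gon without interior vertices. We recover $S$ by attaching this polygon to the boundary of a thin neighbourhood of $T\cup X$.

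To describe the neighbourhood, cut each side in $X$ at its midpoint. This leaves a plane tree with $v-1+2g\leq m+2$ edges, and there are at most $4^{m+2}$ rooted plane trees of this size. There are at most $2^{m+2}$ choices for the $2g$ cut ends, at most $(m+2)^g$ ways to pair them, and $2^g$ ways to decide which pairs are joined with a twist. There are then at most $4^m$ triangulations of the polygon and $N^v$ labellings. Since $(m+2)^gN^v\leq (m+N)^{m/2+2}$, summing over $v\leq m/2+2$ proves the lemma.
\end{proof}

We write $\Ent$ for Shannon entropy and $\|\cdot\|$ for the maximum norm. Let $f$ be uniformly distributed on a finite set, and let $U,U'$ be functions on that set. Directly from the definition,
\begin{equation}\label{condent}
\Ent(U'(f)\mid U(f))=\E\log\frac{|\{f':U(f')=U(f)\}|}{|\{f':U(f')=U(f),\ U'(f')=U'(f)\}|}.
\end{equation}

\begin{observation}\label{gibbs}
There is $c_k$ such that every finitely supported random vector $Y\in\Z^k$ satisfies $\Ent(Y)\leq \E\sqrt{\|Y\|}+c_k$.
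\end{observation}
\begin{proof}
Let $\pi(y)=\mathbb{P}[Y=y]$. By Jensen's inequality,
$$\Ent(Y)-\E\sqrt{\|Y\|}=\E\log\frac{2^{-\sqrt{\|Y\|}}}{\pi(Y)}\leq\log\sum_{y\in\Z^k}2^{-\sqrt{\|y\|}}<\infty.\qedhere$$
\end{proof}

Following Erd\H{o}s and Rado \cite{ER}, we call $r$ distinct sets an \emph{$r$-sunflower} if all their pairwise intersections equal one set, the \emph{kernel}. We use Rao's form of the theorem of Alweiss, Lovett, Wu and Zhang.

\begin{theorem}[\cite{ALWZ,Rao}]\label{sunflower}
There is an absolute constant $C_0$ such that for $r\geq2$ and $m\geq1$, every family of at least $(C_0r\log(rm))^m$ sets of size $m$ contains an $r$-sunflower.
\end{theorem}

The following is the matching lemma of \cite{Kim,MV} in the form that we need.

\begin{lemma}\label{matching}
Let $h,r\geq2$ and $K\geq1$. Let $J$ be a non-empty $h$-graph on $N$ vertices with maximum degree at most $\Delta$ and $|J|\geq N\Delta/K$. Put $\theta=2$ if $r=2$, and $\theta=C_0r\log(rN)$ otherwise. If $\Delta\geq\theta(6K)^{h+1}$, then $J$ has $r$ pairwise edge-disjoint non-empty matchings which cover the same set of vertices.
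\end{lemma}
\begin{proof}
Let $m=\lceil |J|/(2h\Delta)\rceil$. Any $m-1$ edges meet fewer than $|J|/2$ edges of $J$. So $J$ has at least $(|J|/2)^m/m!\geq(|J|/2m)^m$ matchings of size $m$.

If $m=1$, then $|J|/2m\geq\Delta/2K$. If $m\geq2$, then $m\leq|J|/(h\Delta)$, and the same inequality holds. Also $N/(hm)\leq 2K$, so there are at most $(eN/hm)^{hm}\leq(6K)^{hm}$ vertex sets of size $hm$. Hence one of them is the vertex set of at least
$$\left(\frac{\Delta}{2K(6K)^h}\right)^m\geq\theta^m$$
matchings of size $m$. Viewed as sets of edges, $r$ of these matchings form a sunflower. This is trivial for $r=2$, and follows from Theorem \ref{sunflower} otherwise. Deleting the kernel from each of them gives the required matchings.
\end{proof}

\section{Approximate regularity of $H$}\label{regularity}

In this section we find a subgraph whose ridges of each type have nearly equal degrees. For $u\in\mathbb{R}^k$, let $s(u)$ be the second smallest coordinate of $u$, counted with multiplicity. The function $s$ is monotone, and $|s(u)-s(u')|\leq\|u-u'\|$. For a non-empty $k$-partite $k$-graph $F$, let
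$$a(F):=s(\bd_1(F),\dots,\bd_k(F)).$$
We measure irregularity against $a(F)$. This is why the exponent below is $k-2$.

\begin{theorem}\label{regthm}
For $k\geq3$ and $0<\eta<1$ there exist $C',A_0$ such that the following holds for all $A\geq A_0$. Let $H$ be a non-empty $n$-vertex $k$-partite $k$-graph with $|H|\geq C'A(\log n)^{k-2}|\partial H|$. Then $H$ has a non-empty subgraph $F$ such that for all $i\in[k]$,
$$\bd_i(F)\geq A\qquad\text{and}\qquad\Delta_i(F)\leq a(F)^\eta\,\bd_i(F).$$
\end{theorem}
\begin{proof}
Let $\gamma:=\eta/8$. For each $p\in\{1,2,4,\dots\}$ with $p\leq\log n$, let
$$\Lambda_p:=\{\lambda\in(p\Z)^k\cap[0,2\log n]^k: s(\lambda)\leq3p/\gamma\}.$$
We call the members of $\Lambda:=\bigcup_p\Lambda_p$ \emph{labels}, and give $\lambda$ the weight $w(\lambda):=\sqrt{1+s(\lambda)}$.

\begin{claim}\label{net}
For every $u\in[0,\log n]^k$ there is $\lambda\in\Lambda$ with $\|u-\lambda\|\leq1+\gamma s(\lambda)$. Moreover, $\sum_{\lambda\in\Lambda}w(\lambda)\leq C_1(\log n)^{k-2}$ for some $C_1=C_1(k,\gamma)$.
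\end{claim}
\begin{proof}
Let $p$ be the largest power of two not exceeding $\max\{1,\gamma s(u)\}$. Obtain $\lambda$ by rounding each coordinate of $u$ up to a multiple of $p$. Then $s(u)\leq s(\lambda)\leq2p/\gamma+p$. So $\lambda\in\Lambda_p$ and $\|u-\lambda\|\leq p\leq1+\gamma s(\lambda)$.

For the second statement, $|\Lambda_p|\leq k^2(4/\gamma)^2(3\log n/p)^{k-2}$, and each member of $\Lambda_p$ has weight at most $\sqrt{4p/\gamma}$. As $k\geq3$, the sum of $p^{1/2-(k-2)}$ over all powers of two converges.
\end{proof}

Consider a labelling $L:H\to\Lambda$. For $f\in H$, define $u_L(f)\in[0,\log n]^k$ and $x_L(f)\geq0$ by
\begin{align*}
u_L(f)_i&:=\log|\{f'\in H: f^i\subseteq f',\ L(f')=L(f)\}|,\\
x_L(f)&:=\max\{0,\ \|u_L(f)-L(f)\|-1-\gamma s(L(f))\}.
\end{align*}
Thus $x_L(f)$ is small when the label of $f$ predicts the degrees of its ridges within its own label class. Expectations and entropies below refer to a uniformly random edge $f\in H$, which we omit from the notation. Fix a labelling $L$ that minimizes $\E x_L$.

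\begin{claim}\label{fixed}
$\E x_L\leq C_2\,\E w(L)$ for some $C_2=C_2(k)$.
\end{claim}
\begin{proof}
By Claim \ref{net}, there is a labelling $L'$ with $\|u_L-L'\|\leq1+\gamma s(L')$ at every edge. Then $x_{L'}\leq\|u_{L'}-u_L\|$ at every edge.

Let $v_i(f)$ be the logarithm of the number of edges which contain $f^i$ and agree with $f$ in both $L$ and $L'$. It is at most $u_L(f)_i$ and at most $u_{L'}(f)_i$. So \eqref{condent} gives
$$\E|(u_L)_i-(u_{L'})_i|\leq\Ent(L'\mid f^i,L)+\Ent(L\mid f^i,L')\leq2\,\Ent(L-L'),$$
where the first step compares both terms with $v_i$. By the minimality of $L$,
\begin{equation}\label{minimal}
\E x_L\leq\E x_{L'}\leq2k\,\Ent(L-L').
\end{equation}

On the other hand, at every edge we have
$$\|L-L'\|\leq x_L+2+\gamma s(L)+\gamma s(L')\leq x_L+2+2\gamma s(L)+\gamma\|L-L'\|.$$
Since $\gamma\leq1/4$, this gives $\|L-L'\|\leq2x_L+4w(L)^2$. We combine this with \eqref{minimal}, Observation \ref{gibbs} and the inequality $2k\sqrt{2x}\leq x/2+4k^2$ to get
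$$\E x_L\leq2k\big(\E\sqrt{2x_L}+2\,\E w(L)+c_k\big)\leq\tfrac12\E x_L+4k^2+4k\,\E w(L)+2kc_k.$$
The claim follows because $w\geq1$.
\end{proof}

Let $C':=4C_1$ and $H_\lambda:=L^{-1}(\lambda)$.

\begin{claim}\label{class}
Some label $\lambda$ satisfies $|H_\lambda|\geq2A|\partial H|$ and $\sum_{f\in H_\lambda}x_L(f)\leq3C_2w(\lambda)|H_\lambda|$.
\end{claim}
\begin{proof}
Let $W:=\sum_\lambda w(\lambda)|H_\lambda|\geq|H|$. By Claim \ref{net}, the labels which fail the first condition contribute at most $2A|\partial H|\,C_1(\log n)^{k-2}\leq W/2$ to this sum. By Claim \ref{fixed}, those which fail the second contribute at most $W/3$.
\end{proof}

Fix such a label $\lambda$, write $s=s(\lambda)$, and let
$$F:=\{f\in H_\lambda:x_L(f)\leq6C_2w(\lambda)\},\qquad z:=1+\gamma s+6C_2\sqrt{1+s}.$$
By Markov's inequality, $|F|\geq|H_\lambda|/2\geq A|\partial H|$. Hence $\bd_i(F)\geq A$ for all $i$. Every member of $\partial_iF$ lies in at least $2^{\lambda_i-z}$ and at most $2^{\lambda_i+z}$ edges of $H_\lambda$. Therefore
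$$2^{\lambda_i-z-1}\leq\bd_i(F)\leq\Delta_i(F)\leq2^{\lambda_i+z}.$$
In particular $A\leq2^{s+z}$. So if $A_0$ is large, then $s$ is large enough that $z+1\leq2\gamma s$. It follows that $a(F)\geq2^{s-z-1}\geq2^{s/2}$ and
$$\Delta_i(F)\leq2^{2z+1}\bd_i(F)\leq2^{4\gamma s}\bd_i(F)\leq a(F)^{\eta}\,\bd_i(F).\qedhere$$
\end{proof}

\section{Trades in $H$}\label{trades}

We now find a structure slightly stronger than the one that we need. Its name comes from design theory.

\begin{definition}
An \emph{$r$-trade} is a non-empty $k$-graph with a partition $P_1,\dots,P_r$ of its edges such that each of its ridges lies in exactly one edge of each $P_c$.
\end{definition}

\begin{theorem}\label{tradethm}
For $k\geq3$, $r\geq2$ and $\varepsilon>0$ there is $C$ such that the following holds. Let $\mu=1$ if $r=2$, and $\mu=(\log n)^{1+\varepsilon}$ if $r\geq3$. Then every non-empty $n$-vertex $k$-graph $H$ with $|H|\geq C\mu(\log n)^{k-2}|\partial H|$ contains a $k$-partite $r$-trade.
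\end{theorem}
\begin{proof}
We set
$$h:=r(k-1),\qquad\delta:=\frac{\varepsilon}{1+\varepsilon},\qquad\eta:=\frac{\delta}{2(h+1)},\qquad A:=A_1\mu,$$
where $A_1\geq8kr$ is a large constant depending on $k,r,\varepsilon$. A random partition of the vertices shows that $H$ has a $k$-partite subgraph with at least $k^{-k}|H|$ edges. So if $C$ is large, Theorem \ref{regthm} gives a $k$-partite subgraph $F$ with the properties stated there. Write $a=a(F)\geq A$, and number the parts so that $\bd_k(F)$ is the smallest average degree. Let $a_i:=a$ for $i<k$, and $a_k:=8kr$. Then $a_i\leq\bd_i(F)$ for all $i$.

\begin{claim}\label{sample}
$F$ has a non-empty subgraph $G$ such that $\bd_i(G)\geq a_i/4k$ and $\Delta_i(G)\leq3ka_ia^\eta$ for all $i\in[k]$.
\end{claim}
\begin{proof}
Keep each vertex of $V_i$ independently with probability $q_i:=a_i/\bd_i(F)$, and let $Q:=q_1\cdots q_k$. An edge \emph{survives} if all its vertices are kept. Let $G$ consist of the surviving edges $f$ such that, for every $i$, at most $2ka_ia^\eta$ other surviving edges contain $f^i$. Then the bound on $\Delta_i(G)$ holds.

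Given that $f$ survives, the expected number of other surviving edges containing $f^i$ is at most $q_i\Delta_i(F)\leq a_ia^\eta$. By Markov's inequality and a union bound over $i$, we get $\E|G|\geq Q|F|/2$. Moreover, $\E|\partial_iG|\leq(Q/q_i)|\partial_iF|=Q|F|/a_i$. Thus
$$\E\Big[\,|G|-\sum_{i=1}^k\frac{a_i}{4k}|\partial_iG|\,\Big]\geq\frac{Q|F|}{4}>0.$$
Any outcome in which the expression in brackets is positive will do.
\end{proof}

We have $\bd_k(G)\geq2r$. So the members of $\partial_kG$ of degree less than $r$ account for at most half of the edges of $G$. As $\Delta_k(G)\leq24k^2ra^\eta$, at least $|G|/(48k^2ra^\eta)$ members of $\partial_kG$ have degree at least $r$. Split $V_k$ at random into $Z_1,\dots,Z_r$. With probability at least $r^{-r}$, such a ridge extends to an edge of $G$ through every $Z_j$. Hence we can fix the sets $Z_j$ and a set $B\subseteq\partial_kG$ with
\begin{equation}\label{Bsize}
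|B|\geq\frac{|G|}{48k^2r^{r+1}a^\eta},
\end{equation}
together with an edge $f(b,j)\in G$ which contains $b$ and meets $Z_j$, for each $b\in B$ and $j\in[r]$.

Define an $h$-graph $J$ on the vertex set $\partial_1G\cup\dots\cup\partial_{k-1}G$ with the edges
$$e(b):=\{f(b,j)^i:i\in[k-1],\ j\in[r]\},\qquad b\in B.$$
The $h$ ridges listed are distinct. Since $k\geq3$, the set $e(b)$ determines $b$, so $|J|=|B|$.

\begin{claim}
$J$ has $r$ pairwise edge-disjoint non-empty matchings covering the same set of vertices.
\end{claim}
\begin{proof}
Distinct edges of $J$ through a ridge give distinct edges of $G$ through that ridge. So by Claim \ref{sample}, $J$ has maximum degree at most $\Delta:=3ka^{1+\eta}$ and has $N\leq4k^2|G|/a$ vertices. By \eqref{Bsize}, $|J|\geq N\Delta/K$ with $K:=576k^5r^{r+1}a^{2\eta}$. For some $c'=c'(k,r)>0$ we have
$$\frac{\Delta}{(6K)^{h+1}}\geq c'a^{1-\delta}\geq c'A_1^{1-\delta}\mu^{1-\delta}.$$
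If $r\geq3$, then $\mu^{1-\delta}=\log n$, while $N\leq n^k$. So for every $r$ the right side is at least the number $\theta$ of Lemma \ref{matching}, provided that $A_1$ is large. That lemma proves the claim.
\end{proof}

Write these matchings as $\{e(b):b\in B_t\}$ for $t\in[r]$, where $B_1,\dots,B_r$ are disjoint subsets of $B$. For $c\in[r]$, let
$$P_c:=\{f(b,j):t,j\in[r],\ b\in B_t,\ t+j\equiv c\pmod r\},$$
and let $P:=P_1\cup\dots\cup P_r$. Consider a ridge $\rho$ of $P$. If $\rho$ misses $V_k$, then $\rho\in B_t$ for a unique $t$. The edges of $P$ containing it are $f(\rho,1),\dots,f(\rho,r)$, one in each $P_c$. Otherwise $\rho$ meets a unique $Z_j$, and each of the $r$ matchings covers $\rho$ exactly once. So for each $t$ there is exactly one $b\in B_t$ with $\rho\subseteq f(b,j)$. No other edge of $P$ contains $\rho$, and again there is one in each $P_c$. Thus $P$ is an $r$-trade.
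\end{proof}

Theorem \ref{tradethm}, applied with $\varepsilon/2$, implies Theorem \ref{rtheorem}.

\section{Proof of Theorem \ref{main}}\label{lower}

A $k$-partite $2$-trade $P_1\cup P_2$ is a closed pseudomanifold. It is orientable: orient the edges of $P_1$ by the order of the parts, and those of $P_2$ in the opposite way. As $|\partial H|\leq n^{k-1}$, Theorem \ref{tradethm} gives everything in Theorem \ref{main} except the lower bound.

For the lower bound it is enough to find, for all large $n$, a suitable $k$-graph with $k$ parts $V_1,\dots,V_k$ of size $n$. Let $I:=[k-2]$ and $t:=\lfloor(\log n)/4k\rfloor$. Let $0<\xi<1$ be a constant, depending only on $k$, to be chosen in Claim \ref{large}. A \emph{transversal} is a $k$-set $f$ meeting every part, and we call $f^i$ an \emph{$i$-ridge}.

\begin{construction}\label{const}
For every $i\in I$, give each $i$-ridge independently a random \emph{level}. The level is $j$ with probability $2^{-j}$ for $j\in[t]$, and is $0$ with the remaining probability. Write $\ell_i(f)$ for the level of $f^i$. Given the levels, put each transversal $f$ with $\min_{i\in I}\ell_i(f)\geq1$ into $H$ independently with probability
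$$\frac{\xi}{n}\prod_{i\in I}2^{\ell_i(f)}.$$
\end{construction}

This probability is at most $n^{-3/4}$. For each vector in $[t]^I$, a given transversal is an edge with that vector of levels with probability $\xi/n$. Thus
\begin{equation}\label{edges}
\E|H|=\xi\,t^{k-2}n^{k-1}.
\end{equation}

We study $H$ through its two-dimensional links. For $i\in I$, an \emph{$i$-slice} is a set $y$ consisting of one vertex from each $V_j$ with $j\in I\setminus\{i\}$. If $k=3$, the only slice is the empty set. In total there are $(k-2)n^{k-3}$ slices. A \emph{surface in $y$} is a set $S$ of transversals containing $y$ such that $\{f\setminus y:f\in S\}$ is a closed pseudomanifold on $V_i\cup V_{k-1}\cup V_k$. It is \emph{small} if it is connected and $|S|<n^{3/2}$. It is \emph{large} if none of its components is small.

Let $S$ be a surface of size $m$ in an $i$-slice $y$. Each of its $i$-ridges is shared by exactly two members of $S$. For $j\in I\setminus\{i\}$, its $j$-ridges are all distinct, because $f^j\supseteq f\setminus y$. Hence for any prescribed values $\ell^*_j(f)\in[t]$,
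\begin{equation}\label{prob}
\mathbb{P}\big[S\subseteq H\text{ and }\ell_j(f)=\ell^*_j(f)\text{ for all }f\in S,\ j\in I\big]\leq\Big(\frac\xi n\Big)^m\prod_{f\in S}2^{\ell^*_i(f)/2}.
\end{equation}

\begin{claim}\label{small}
The expected number of small surfaces contained in $H$ is $o(n^{k-1})$.
\end{claim}
\begin{proof}
By Lemma \ref{count} and \eqref{prob}, the expected number in one slice is at most
$$\sum_{1\leq m<n^{3/2}}(m+3n)^2\left(\frac{C_*\sqrt{m+3n}\;t^{k-2}\,2^{t/2}}{n}\right)^m.$$
Here $\sqrt{m+3n}\leq2n^{3/4}$ and $2^{t/2}\leq n^{1/24}$. So the fraction is at most $n^{-1/5}$ for large $n$, and the sum is $O(n^{9/5})$. There are $O(n^{k-3})$ slices.
\end{proof}

Every surface has at most $2n^2$ members. For a surface $S$ of size $m$, let
$$\tau(S):=\lfloor\log(n^2/m)\rfloor\in\mathcal{T}:=\{-1,0,\dots,\lfloor\log n\rfloor\}\quad\text{when $S$ is large},$$
so that
\begin{equation}\label{tau}
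m\leq n^22^{-\tau(S)}<2m.
\end{equation}
The next claim says that on a large surface in an $i$-slice, the level $\ell_i$ stays closer to $\tau(S)$ than the other levels stay to any functions of $f_i$. For $k=3$ its right side is zero, and it says that $H$ has no large surface.

\begin{claim}\label{large}
If $\xi$ is small enough, then the following holds with probability at least $1-n^{-2}$. For every $i\in I$, every large surface $S\subseteq H$ in an $i$-slice, and all functions $g_j:V_i\to\mathcal{T}$ with $j\in I\setminus\{i\}$,
\begin{equation}\label{key}
|S|+\sum_{f\in S}|\ell_i(f)-\tau(S)|\leq\frac1k\sum_{f\in S}\ \sum_{j\in I\setminus\{i\}}|\ell_j(f)-g_j(f_i)|.
\end{equation}
\end{claim}
\begin{proof}
Fix an $i$-slice $y$. For $j\in[t]$, the number of $i$-ridges of level $j$ containing $y$ is binomial with mean $n^22^{-j}\geq n^{7/4}$. By Chernoff's inequality, with probability at least $1-te^{-n^{7/4}/3}$ each of these numbers is at most twice its mean. Suppose that this happens, and let $S\subseteq H$ be a large surface in $y$, with $m=|S|$ and $\tau=\tau(S)$. By \eqref{tau}, for each $x\geq1$ at most $4n^22^{-\tau-x}\leq8m2^{-x}$ members of $S$ have $\ell_i(f)=\tau+x$. Therefore
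\begin{equation}\label{capacity}
\sum_{f\in S}\max\{0,\ell_i(f)-\tau\}\leq8m\sum_{x\geq1}x2^{-x}=16m.
\end{equation}
So it remains to bound the probability that some large $S\subseteq H$ in $y$ and some $(g_j)$ satisfy \eqref{capacity} and violate \eqref{key}. We take a union bound over $m\geq n^{3/2}$, over $S$, over $(g_j)$ and over the levels on $S$. Note that $m$ determines $\tau$.

First we count the choices for $S$. There are at most $2^m$ choices for the list of sizes of its components. Each size $m'$ satisfies $3n\leq m'\leq m$. So by Lemma \ref{count}, there are at most
$$C_*^{m'}(2m')^{m'/2+2}\leq(6C_*)^{m'}m^{m'/2}$$
choices for a component of size $m'$. By \eqref{tau}, the number of choices for $S$ is at most
\begin{equation}\label{choices}
(12C_*)^mm^{m/2}\leq\big(12C_*\,n\,2^{-\tau/2}\big)^m.
\end{equation}
The number of choices for $(g_j)$ is at most $(\log n+2)^{kn}\leq2^m$.

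Now fix $S$, $(g_j)$ and values of the levels which satisfy \eqref{capacity} and violate \eqref{key}. Let $D$ be the sum on the left of \eqref{key}, and let $D'$ be the double sum on the right. By \eqref{capacity},
$$\sum_{f\in S}(\ell_i(f)-\tau)\leq32m-D.$$
The violation means that $D>D'/k-m$. So by \eqref{prob}, the probability that $S\subseteq H$ with these levels is at most
$$\Big(\frac{\xi\,2^{\tau/2}}{n}\Big)^m2^{16m-D/2}\leq\Big(\frac{2^{17}\xi\,2^{\tau/2}}{n}\Big)^m2^{-D/4-D'/4k}.$$
The sum of $2^{-D/4-D'/4k}$ over all values of the levels is at most $C_3^m$, where
$$C_3:=\Big(\sum_{x\in\Z}2^{-|x|/4k}\Big)^{k-2}.$$
Together with \eqref{choices}, the union bound is at most
$$\sum_{m\geq n^{3/2}}\big(24\cdot2^{17}C_*C_3\,\xi\big)^m.$$
We choose $\xi$ so that the base is at most $1/2$. Then the sum is at most $2^{1-n^{3/2}}$. A union bound over the slices finishes the proof.
\end{proof}

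Let $X$ be the number of small surfaces in $H$. The outcomes in which Claim \ref{large} fails contribute at most $n^{k-2}$ to $\E|H|$. So by \eqref{edges} and Claim \ref{small}, there is an outcome in which the conclusion of Claim \ref{large} holds and
$$|H|-X\geq\tfrac12\,\xi\,t^{k-2}n^{k-1}.$$
Delete one edge from each small surface, and call the result $H'$. It has $\Omega(n^{k-1}(\log n)^{k-2})$ edges.

Suppose that $H'$ contains a closed pseudomanifold $P$. For every slice $y$, the set $S_y:=\{f\in P:y\subseteq f\}$ is empty or a surface in $y$. In the latter case it is large, as $H'$ has no small surface. For $f\in P$ and $i\in I$, let $\tau_i(f):=\tau(S_y)$, where $y$ is the $i$-slice contained in $f$. Put
$$D_i:=\sum_{f\in P}|\ell_i(f)-\tau_i(f)|,$$
and choose $i\in I$ for which $D_i$ is largest.

Consider an $i$-slice $y$ with $S_y\neq\emptyset$, and let $j\in I\setminus\{i\}$. For $f\in S_y$, the $j$-slice contained in $f$ is $(y\setminus V_j)\cup\{f_i\}$. So there is a function $g_j:V_i\to\mathcal{T}$ with $\tau_j(f)=g_j(f_i)$ for all $f\in S_y$. We apply \eqref{key} to $S_y$ with these functions and sum over $y$. The sets $S_y$ partition $P$, so
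$$|P|+D_i\leq\frac1k\sum_{j\in I\setminus\{i\}}D_j\leq D_i.$$
This is impossible because $P$ is non-empty. Hence $H'$ contains no closed pseudomanifold, and Theorem \ref{main} follows. \qed

\section{What happens if $H$ is denser or $r\geq3$?}\label{questions}

Denser hypergraphs contain smaller pseudomanifolds. For $0<\alpha<1/2$, Dotterrer, Guth and Kahle \cite{DGK} showed that $n^{2+\alpha}$ triangles on $n$ vertices force a non-zero $2$-cycle modulo $2$ of size $O(n^{2-2\alpha})$, and that this exponent is best possible. The same exponent governs immersed surfaces.

\begin{proposition}
Let $0<\alpha<1/2$ and let $n$ be large. Every $n$-vertex $3$-graph with at least $n^{2+\alpha}$ edges contains a closed pseudomanifold with $O(n^{2-2\alpha}(\log n)^2)$ edges. There are such $3$-graphs in which every closed pseudomanifold has $\Omega(n^{2-2\alpha})$ edges.
\end{proposition}
\begin{proof}
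Let $C$ be as in Theorem \ref{main}, and let $N=\lceil4Cn^{1-\alpha}\log n\rceil$. A random set of $N$ vertices spans on average at least $\frac12n^{\alpha-1}N^3\geq2CN^2\log N$ edges. So some such set spans a closed pseudomanifold, which has at most $N^2$ edges.

For the second statement, take each triple independently with probability $p=12n^{\alpha-1}$. If $\beta>0$ is a small constant and $m\leq\beta n^{2-2\alpha}$, then $C_*p\sqrt{m+n}\leq1/2$. By Lemma \ref{count}, the expected number of connected closed pseudomanifolds with at most $\beta n^{2-2\alpha}$ edges is at most $\sum_m(m+n)^22^{-m}=O(n^2)$. The expected number of edges is $(2-o(1))n^{2+\alpha}$, so we can delete an edge from each of them.
\end{proof}

We do not claim that Theorem \ref{rtheorem} is sharp. The only source of its extra factor $(\log n)^{1+\varepsilon}$ is the logarithm in Theorem \ref{sunflower}. If the sunflower conjecture of \cite{ER} is true, then Lemma \ref{matching} holds with $\theta$ depending only on $r$, and Theorem \ref{tradethm} holds with $\mu=1$ for all $r$. For graphs and $r\geq3$ the extremal number is $\Theta(n\log\log n)$ by \cite{JS,PRS}, which differs in order from the case $r=2$. We do not know whether this happens for $k\geq3$.

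\begin{question}
Let $k,r\geq3$. Consider $n$-vertex $k$-graphs with no non-empty subgraph in which every ridge has degree $r$. Is the maximum number of edges $\Theta(n^{k-1}(\log n)^{k-2})$?
\end{question}

Finally, our two constants in Theorem \ref{main} are far apart, even in the first case.

\begin{question}
Does $p_3(n)/(n^2\log n)$ converge, and if so, to what limit?
\end{question}

\end{document}
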